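\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\ch}{\mathfrak{h}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\title[Connectedness of equilibrium crystals]{Connectedness of equilibrium crystals for an arbitrary anisotropic perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Almgren asked whether a set minimizing an anisotropic perimeter plus a convex potential energy at fixed volume must be convex, or at least connected. We prove that it is always connected. This holds in every dimension, for every volume, for every Wulff shape (polyhedra included) and for every convex potential bounded from below, possibly with infinite values. We also prove convexity and uniqueness for the problem without volume constraint, and for all volumes from the Cheeger volume on. This confirms a conjecture of De Philippis and Goldman. The proofs rest on a Brunn--Minkowski property of arbitrary, possibly non-convex, variational subsolutions (see Theorem \ref{thm:mink}).
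\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Approximation by smooth problems gives information on \emph{one} minimizer of a variational problem. To describe \emph{all} of them one needs some form of rigidity. For Steiner's symmetrisation, rigidity was studied by Cagnetti, Colombo, De Philippis and Maggi \cite{CCDM} in the Euclidean case, and by Perugini \cite{Per} for the anisotropic perimeter. The latter paper shows how much can be lost when the Wulff shape has corners: for instance, a rectangle can be sheared without any change in its surface energy.

In this work we study all the minimizers of the classical free energy of a crystal in a convex potential, for the same general class of Wulff shapes as in \cite{Per}. No symmetry is assumed, and neither regularity theory nor a strong maximum principle is available. Our main result, Theorem \ref{thm:main}, states that every minimizer is connected.

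Section \ref{sec:gmt} collects some standard facts, and Section \ref{sec:sub} contains the elementary properties of subsolutions. In Section \ref{sec:pde} we introduce a family of elliptic equations. We use it in Section \ref{sec:mink} to study Minkowski combinations of subsolutions, and in Section \ref{sec:cheeger} to settle an equality case. The main results are deduced in Section \ref{sec:main}.

\subsection{Anisotropic perimeter and free energy}
Throughout the paper $n\geq2$, $|E|$ is the Lebesgue measure of $E\subset\R^n$, and
\begin{equation}\label{HK}
K\subset\R^n\text{ is a bounded, open, convex neighbourhood of the origin.}
\end{equation}
The surface tension with Wulff shape $K$ is $\phi_K(p)=\sup\{p\cdot z:z\in K\}$. The anisotropic perimeter is
\[
P_K(E)=\int_{\partial^*E}\phi_K(\nu^E)\,d\Hn,
\]
where $\partial^*E$ is the reduced boundary and $\nu^E$ the outer normal. We set $P_K(E)=\infty$ if $E$ is not of finite perimeter, and we write $P$ for the Euclidean perimeter. A set $E$ of finite perimeter is \emph{indecomposable} if it has no partition into sets $E_1,E_2$ of positive volume with $P(E)=P(E_1)+P(E_2)$.

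On the potential we only assume that
\begin{equation}\label{Hg}
\begin{gathered}
g:\R^n\to[0,\infty]\text{ is convex and lower semicontinuous,}\\
\Omega:=\operatorname{int}\{g<\infty\}\neq\emptyset.
\end{gathered}
\end{equation}
This includes a convex container, with or without gravity. We call $g$ \emph{coercive} if its sublevel sets are bounded. The free energy of a set of finite volume is
\[
\F(E)=P_K(E)+\int_Eg\,dx,
\]
and for $0<m<\infty$ we let $e(m)=\inf\{\F(E):|E|=m\}$. An \emph{equilibrium crystal} is a set $E$ with $0<|E|<\infty$ and $\F(E)=e(|E|)<\infty$. Statements about convexity and uniqueness are understood up to negligible sets.

\subsection{Almgren's question}
The following question is attributed to Almgren (see \cite{McC} and \cite[p.~146]{FM}): \emph{is every equilibrium crystal convex, or at least connected?}

In the plane, Avron, Taylor and Zia \cite{ATZ} treated gravity, McCann \cite{McC} proved that the components of a minimizer are convex, and convexity was then obtained in \cite{DG,Ind}. For small volumes the question was studied by Figalli and Maggi \cite{FM} and, for polyhedral $K$, by Figalli and Zhang \cite{FZ}. Convexity for large volumes goes back to \cite{ACC,CC,CCMN}. A conditional result in dimension three is given in \cite{IK}.

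For arbitrary volume and dimension, the reference result is due to De Philippis and Goldman \cite[Theorems 1.1 and 1.4]{DG}. They assume that $\phi_K\in C^{3,\alpha}(\R^n\setminus\{0\})$ is uniformly elliptic and that $g\in C^{1,\alpha}(\R^n)$ is convex and coercive. They prove that minimizers without volume constraint are convex. If $n=2$ or $g$ is strictly convex, they also prove that equilibrium crystals have connected boundary. For smooth, strictly convex and coercive $g$, Bagagiolo, De Philippis and Goldman \cite{BDG} recently proved uniqueness for the unconstrained problem and for large volumes.

Both papers test the second variation with a two-point function, and so depend on the regularity of minimizers. In \cite[Remark 1.5]{DG} the authors conjecture that their results hold for general surface tensions, such as crystalline ones, and for non-smooth convex potentials.

\subsection{Statement of the main results}
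Our first theorem answers the connectedness part of Almgren's question for all $K$ and $g$ as above.

\begin{theorem}\label{thm:main}
Let $K$ and $g$ satisfy \eqref{HK} and \eqref{Hg}. Then every equilibrium crystal is indecomposable. Moreover, it is equivalent to a bounded, connected, open set with connected boundary.
\end{theorem}

To state the other results, let
\[
h=\inf\left\{\frac{\F(G)}{|G|}:0<|G|<\infty\right\},\qquad \F_\lambda(G)=\F(G)-\lambda|G|.
\]
A set attaining the infimum is called a \emph{Cheeger set}.

\begin{theorem}\label{thm:free}
Let $K$ and $g$ satisfy \eqref{HK} and \eqref{Hg}, and let $\lambda\in\R$. Among sets of finite volume, $\F_\lambda$ has at most one minimizer of positive volume, and this minimizer is convex. In particular there is at most one Cheeger set. It exists if and only if $g$ is coercive.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:free} extend the two main theorems of \cite{DG} in the way conjectured there. Let $m_*$ be the volume of the Cheeger set if $g$ is coercive, and let $m_*=\infty$ otherwise. Theorem \ref{thm:main} is a consequence of the following dichotomy.

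\begin{theorem}\label{thm:profile}
Let $K$ and $g$ satisfy \eqref{HK} and \eqref{Hg}, and let $0<m<\infty$.
\begin{itemize}
\item[i)] If $m\leq m_*$, then
\[
\frac{e(m)}{m}<\frac{\F(G)}{|G|}\qquad\text{whenever }0<|G|<m\text{ and }\F(G)<\infty.
\]
\item[ii)] If $m_*\leq m<|\Omega|$, then there is exactly one equilibrium crystal of volume $m$, and it is convex.
\end{itemize}
\end{theorem}

Part i) says that a crystal can grow while lowering its energy per unit volume. For $g=0$ one simply dilates. For general $g$ a dilation may raise the potential energy too much, and we replace it by a Minkowski combination with a better set. This works in the following class. We denote by $\spt A$ the set of points $x$ such that $|A\cap B(x,r)|>0$ for every $r>0$.

\begin{definition}\label{def:sub}
A set $A$ with $0<|A|<\infty$ and $\F(A)<\infty$ is a \emph{$\lambda$-subsolution} if
\[
\F_\lambda(A)\leq\F_\lambda(G)\qquad\text{for every measurable }G\subset A.
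\]
\end{definition}

A subsolution is equivalent to its support, which is compact (Lemma \ref{lem:density}). We always identify the two.

\begin{theorem}\label{thm:mink}
Let $A_i$ be a $\lambda_i$-subsolution for $i=0,1$, and let $t\in(0,1)$. Then $(1-t)A_0+tA_1$ is a $((1-t)\lambda_0+t\lambda_1)$-subsolution.
\end{theorem}

It is essential for our purposes that $A_0$ and $A_1$ need not be convex. The proof combines two known ideas. The first is to describe minimizers of $\F_\lambda$ as level sets of a single function \cite{ACC,CC}. The second is the concavity maximum principle \cite{Kor,ALL}, applied to three different solutions as in \cite{Sal}. For convex domains and the Euclidean perimeter, related Minkowski inclusions are obtained in \cite{GPS}.

Theorem \ref{thm:mink} gives Theorem \ref{thm:free} quickly when $\lambda>h$. The case $\lambda=h$ is a rigidity problem. For the Euclidean perimeter in a convex container it is the uniqueness theorem of \cite{CCN,AC}. We solve it by adding a gradient term to the equation and using that the maximum principle is jointly convex in the coefficient of this term.

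\begin{remark}
Suppose that $K$ and $g$ are symmetric about $\{x_n=0\}$. By Steiner's inequality for $P_K$ (see \cite{Per}), the Steiner symmetral of an equilibrium crystal is again an equilibrium crystal. It is therefore indecomposable, and the most basic obstruction to rigidity considered in \cite{CCDM,Per} never occurs for these sets.
\end{remark}

\begin{remark}
We do not prove that equilibrium crystals are convex when $m<m_*$. In dimension $n\geq3$, that part of Almgren's question is not settled here.
\end{remark}

\section{Basic facts on sets of finite perimeter}\label{sec:gmt}

We refer to \cite{AFP,Mag} for the background. The functional $\rho\mapsto\int\phi_K(-D\rho)$ on $BV(\R^n)$ is lower semicontinuous in $L^1$, and so are $P_K$ and $\F$. For sets $E,G$ of finite volume and finite perimeter, and for every convex set $D$,
\begin{gather}
P_K(E\cup G)+P_K(E\cap G)\leq P_K(E)+P_K(G),\label{submod}\\
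P_K(E\cap D)\leq P_K(E),\label{cut}\\
n|K|^{1/n}|E|^{1-1/n}\leq P_K(E).\label{wulff}
\end{gather}
By Wulff's inequality \eqref{wulff},
\begin{equation}\label{vol}
|E|>0,\quad P_K(E)\leq\Lambda|E|\qquad\Longrightarrow\qquad|E|\geq(n/\Lambda)^n|K|.
\end{equation}
If $E$ and $G$ are disjoint, then by \cite[Theorem 16.3]{Mag}
\begin{equation}\label{disjoint}
P_K(E\cup G)=P_K(E)+P_K(G)-\int_{\partial^*E\cap\partial^*G}\big(\phi_K(\nu^G)+\phi_K(-\nu^G)\big)\,d\Hn.
\end{equation}
If $G$ is bounded and $z\in C^1(\R^n;K)$, the divergence theorem gives
\begin{equation}\label{div}
\int_G\diver z\,dx\leq P_K(G).
\end{equation}
Finally, for a measurable function $f\geq0$ we set
\[
\ch(f)=\inf\left\{\frac1{|G|}\Big(P_K(G)+\int_Gf\,dx\Big):0<|G|<\infty\right\},
\]
so that $h=\ch(g)$. By the coarea formula, every non-negative $\rho\in W^{1,1}(\R^n)$ satisfies
\begin{equation}\label{coarea}
\int\big(\phi_K(-\nabla\rho)+f\rho\big)\,dx\geq\ch(f)\int\rho\,dx.
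\end{equation}

\section{Preliminary results on subsolutions}\label{sec:sub}

Taking $G=\emptyset$ in Definition \ref{def:sub}, we see that every $\lambda$-subsolution $A$ satisfies
\begin{equation}\label{ratio}
\F(A)\leq\lambda|A|.
\end{equation}
A $\lambda$-subsolution is also a $\lambda'$-subsolution for every $\lambda'\geq\lambda$.

\begin{lemma}\label{lem:density}
There are $c_0=c_0(K)>0$ and $r_0=r_0(K,\lambda)>0$ such that every $\lambda$-subsolution $A$ satisfies
\begin{equation}\label{density}
|A\cap B(x,r)|\geq c_0r^n\qquad\text{for all }x\in\spt A,\ 0<r\leq r_0.
\end{equation}
In particular $\spt A$ is compact and equivalent to $A$.
\end{lemma}

\begin{proof}
Let $V(r)=|A\cap B(x,r)|$. Since $g\geq0$, we have $P_K(A)\leq P_K(A\setminus B(x,r))+\lambda V(r)$. By \eqref{wulff} and \eqref{disjoint}, for a.e.\ $r$,
\[
n|K|^{1/n}V(r)^{1-1/n}\leq P_K(A\cap B(x,r))\leq\lambda V(r)+(\diam K)\,V'(r).
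\]
For $r\leq r_0$, the term $\lambda V(r)$ is at most half of the left-hand side. Since $V>0$, integration gives \eqref{density}. As $|A|<\infty$, this estimate forces $\spt A$ to be bounded. By Lebesgue's density theorem it also gives $|\spt A\setminus A|=0$.
\end{proof}

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[i)] If $0<|G|<\infty$ and $\F(G)\leq\lambda|G|$, then $G$ contains a $\lambda$-subsolution, up to a negligible set.
\item[ii)] If $A$ is a $\lambda$-subsolution and $|G|<\infty$, then $\F(G\cup A)\leq\F(G)+\lambda|A\setminus G|$. Finite unions of $\lambda$-subsolutions are $\lambda$-subsolutions.
\item[iii)] If $\lambda$-subsolutions $A_j$ converge to a compact set $A$ in the Hausdorff distance, then $|A_j\Delta A|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By the direct method, $\F_\lambda$ has a minimizer among the subsets of $G$. If the minimum is negative, this minimizer has positive volume. Otherwise $G$ itself is a minimizer.

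ii) By \eqref{submod},
\[
\F(G\cup A)\leq\F(G)+\F(A)-\F(A\cap G)\leq\F(G)+\lambda|A\setminus G|.
\]
Applying this twice gives $\F_\lambda(A\cup A')\leq\F_\lambda(G)$ for two $\lambda$-subsolutions $A,A'$ and every $G\subset A\cup A'$.

iii) By \eqref{ratio} the perimeters are bounded, so the sequence is precompact in $L^1$. Any limit $G$ is contained in $A$. By \eqref{density} it has positive lower density at every point of $A$. Hence $|A\setminus G|=0$.
\end{proof}

Let $D$ be a compact set on which $g$ is not identically $\infty$. For $k\geq1$ we define
\[
g_D^k(x)=\min_{y\in D}\big\{g(y)+k|x-y|\big\}.
\]
This function is $k$-Lipschitz, $g_D^k(x)-k|x|$ is bounded, and $g_D^k\geq k\dist(\cdot,D)$. On $D$ it increases to $g$ as $k\to\infty$. It decreases when $D$ is enlarged, and it is convex when $D$ is convex. If $D_t=(1-t)D_0+tD_1$, the convexity of $g$ gives
\begin{equation}\label{data}
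g^k_{D_t}((1-t)x+ty)\leq(1-t)g^k_{D_0}(x)+t\,g^k_{D_1}(y)\qquad\text{for all }x,y\in\R^n.
\end{equation}

\begin{lemma}\label{lem:compact}
Let $D$ be as above and let $k_j\to\infty$.
\begin{itemize}
\item[i)] Suppose that $0<|G_j|<\infty$ and $P_K(G_j)+\int_{G_j}g_D^{k_j}\leq\Lambda|G_j|$. Then, along a subsequence, $G_j$ converges in $L^1$ to a set $G\subset D$ with $|G|>0$, and
\[
\F(G)\leq\liminf_{j\to\infty}\Big(P_K(G_j)+\int_{G_j}g_D^{k_j}\,dx\Big).
\]
\item[ii)] Suppose that $D$ is a subsolution, and that $w_j\geq0$ converge weakly$^*$ to $w$ in $L^\infty(\R^n)$. Then there is $G\subset D$ with $|G|>0$ and
\[
\frac1{|G|}\Big(\F(G)+\int_Gw\,dx\Big)\leq\liminf_{j\to\infty}\ch\big(g_D^{k_j}+w_j\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For every $\delta>0$ we have $|G_j\cap\{\dist(\cdot,D)>\delta\}|\leq\Lambda|G_j|/(k_j\delta)$. Hence volumes and perimeters are bounded, and a subsequence converges in $L^1$ to some $G\subset D$. By \eqref{vol}, $|G|>0$. The inequality in i) follows from lower semicontinuity and monotone convergence.

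For ii), pass to a subsequence realizing the lower limit, which is finite because $D$ is a competitor. Then apply i) to almost minimizers in the definition of $\ch(g_D^{k_j}+w_j)$.
\end{proof}

\section{A family of elliptic equations}\label{sec:pde}

\subsection{Regularization of the surface tension}
For $z\in K$ let
\[
\Theta(z)=\Big(\int_{\mathbb S^{n-1}}\big(\phi_K(\omega)-z\cdot\omega\big)^{-n}\,d\Hn(\omega)\Big)^{-1/n},\qquad\gamma(z)=\sqrt{\Theta(z)}.
\]
The function $\Theta$ is smooth and positive, and it is concave by the reverse Minkowski inequality. If $z_0\in\partial K$ has outer normal $\omega_0$, then $\phi_K(\omega)-z_0\cdot\omega=O(|\omega-\omega_0|)$. By Fatou's lemma, $\Theta(z)\to0$ as $z\to z_0$. Thus $\gamma$ extends to a continuous concave function on $\overline K$ that vanishes exactly on $\partial K$. We set $\Gamma=\max\gamma$.

The Hessian of $\gamma$ is negative definite. Indeed, if $\partial_{vv}\gamma=0$ at some point for some $v\neq0$, then $\partial_v\Theta=\partial_{vv}\Theta=0$ there. This is impossible, because $\partial_{vv}(\Theta^{-n})>0$. Define
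\[
H(p)=\max_{z\in\overline K}\{z\cdot p+\gamma(z)\}\geq\phi_K(p).
\]
Since $\gamma((1-s)z_0)\geq\sqrt s\,\gamma(0)$ for $z_0\in\partial K$ and $s\in[0,1]$, the maximum is attained in $K$. Therefore $H$ is smooth, $\nabla^2H>0$, the map $\nabla H=(-\nabla\gamma)^{-1}$ is a diffeomorphism of $\R^n$ onto $K$, and
\begin{equation}\label{legendre}
H(p)=p\cdot\nabla H(p)+\gamma(\nabla H(p)).
\end{equation}

\subsection{A concavity maximum principle}
In the rest of this section $k\geq1$ is fixed. We call $f\geq0$ a \emph{datum} if it is $k$-Lipschitz and $f(x)-k|x|$ is bounded. For $\eta>0$ and $\beta\geq0$ we consider the equation
\begin{equation}\label{pde}
u=\diver z+\beta\gamma(z)+f\quad\text{in }\R^n,\qquad\text{where }z=\nabla H(\nabla u/\eta).
\end{equation}

\begin{lemma}\label{lem:pde}
Let $\eta>0$.
\begin{itemize}
\item[i)] For every datum $f$ and every $\beta\geq0$, equation \eqref{pde} has a $k$-Lipschitz solution $u\in C^2(\R^n)$ with bounded Hessian. Moreover $\sup|u-f|$ is bounded independently of $\eta$.
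\item[ii)] Let $t\in(0,1)$, and let $u_0,u_1,u_t$ be such solutions for $(\beta_0,f_0)$, $(\beta_1,f_1)$, $(\beta_t,f_t)$. Assume that $\beta_t=(1-t)\beta_0+t\beta_1$ and that $f_t((1-t)x+ty)\leq(1-t)f_0(x)+tf_1(y)$ for all $x,y$. Then
\begin{equation}\label{three}
u_t((1-t)x+ty)\leq(1-t)u_0(x)+tu_1(y)\qquad\text{for all }x,y\in\R^n.
\end{equation}
In particular, $u$ is convex if $f$ is convex.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following elementary fact. If $W\in C^2(\R^N)$ is bounded from above, then there is a sequence of points along which
\begin{equation}\label{omori}
W\to\sup W,\qquad\nabla W\to0,\qquad\nabla^2W\leq o(1)\,\mathrm{Id}.
\end{equation}
To see this, maximize $W(X)-\delta|X|^2$ and let $\delta\to0$.

\textbf{Step 1.} We prove i). Modify $H$ outside $B(0,(k+1)/\eta)$ so that it stays smooth and its Hessian lies between two positive multiples of the identity. Cut off $\gamma\circ\nabla H$ outside the same ball. The equation becomes
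\begin{equation}\label{modified}
u=\diver a(\nabla u)+b(\nabla u)+f,
\end{equation}
where $a$ is smooth and uniformly elliptic, and $b$ is smooth with compact support.

Let $\bar f$ be a mollification of $f$. The Dirichlet problem for \eqref{modified} in $B(0,R)$ with boundary values $\bar f$ has a classical solution \cite[Chapter 15]{GT}. For a large constant $M$, independent of $R$, this solution lies between $\bar f-M$ and $\bar f+M$ by the maximum principle. Interior $C^{1,\alpha}$ and Schauder estimates then bound its gradient in $C^{1,\alpha}$, uniformly on unit balls away from the boundary. Letting $R\to\infty$ we obtain an entire $C^2$ solution with $u-f$, $\nabla u$ and $\nabla^2u$ bounded.

Fix $v\in\R^n$ and apply \eqref{omori} to $W(x)=u(x+v)-u(x)$. Subtracting the equations at $x+v$ and at $x$, we get $\sup W\leq k|v|$. So $u$ is $k$-Lipschitz, and it solves the original equation \eqref{pde}.

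Since $z$ takes values in $K$, the average of $u-f$ on any unit ball is bounded in terms of $K$ and $\beta$. As $u-f$ is $2k$-Lipschitz, the last assertion of i) follows.

\textbf{Step 2.} We prove ii). The function
\[
W(x,y)=u_t((1-t)x+ty)-(1-t)u_0(x)-tu_1(y)
\]
is bounded from above, because each $u_i-f_i$ is bounded. Take a sequence as in \eqref{omori} and write $x_t=(1-t)x+ty$. The gradients $\nabla u_t(x_t)$, $\nabla u_0(x)$ and $\nabla u_1(y)$ differ by $o(1)$. Testing $\nabla^2W$ on vectors of the form $(v,v)$ gives
\[
\nabla^2u_t(x_t)\leq(1-t)\nabla^2u_0(x)+t\nabla^2u_1(y)+o(1)\,\mathrm{Id}.
\]
Now $\diver z=\eta^{-1}\operatorname{tr}(\nabla^2H(\nabla u/\eta)\nabla^2u)$, and all gradients and Hessians are bounded. It follows that
\begin{align*}
\diver z_t(x_t)&\leq(1-t)\diver z_0(x)+t\diver z_1(y)+o(1),\\
\beta_t\gamma(z_t(x_t))&=(1-t)\beta_0\gamma(z_0(x))+t\beta_1\gamma(z_1(y))+o(1).
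\end{align*}
By \eqref{pde} and the assumption on the data, $\sup W\leq0$.
\end{proof}

\subsection{The limit as $\eta\to0$}
Let $u_\eta$ be the solution given by Lemma \ref{lem:pde}, and let $z_\eta$ be the corresponding field. For fixed $\beta$ and $f$, the functions $u_\eta$ are $k$-Lipschitz and $u_\eta(x)-k|x|$ is uniformly bounded. In particular they are precompact for locally uniform convergence, and their sublevel sets are uniformly bounded.

\begin{lemma}\label{lem:levels}
Let $\beta=0$, and let $u$ be a limit of $u_\eta$ along a sequence $\eta\to0$. Then
\begin{equation}\label{calib}
\int_G(u-f)\,dx\leq P_K(G)\qquad\text{for every bounded measurable }G,
\end{equation}
and equality holds if $G=\{u\leq s\}$ for some $s\in\R$.
\end{lemma}

\begin{proof}
Inequality \eqref{calib} follows from \eqref{div}. By \eqref{legendre}, $\phi_K(\nabla u_\eta)\leq z_\eta\cdot\nabla u_\eta+\eta\Gamma$. Let $\chi\in C^1(\R)$ be non-increasing, equal to $1$ on $(-\infty,s]$ and to $0$ on $[s+\delta,\infty)$. Integrating by parts,
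\[
\int\phi_K\big(-\nabla(\chi\circ u_\eta)\big)\,dx\leq\int\chi(u_\eta)(u_\eta-f)\,dx+\eta\Gamma\int|\chi'(u_\eta)|\,dx.
\]
Let first $\eta\to0$ and then $\delta\to0$. By lower semicontinuity, $P_K(\{u\leq s\})\leq\int_{\{u\leq s\}}(u-f)\,dx$.
\end{proof}

For $\beta>0$ we set $\Psi_\beta(p,s)=\max_{z\in\overline K}\{z\cdot p+\beta s\gamma(z)\}$ and
\[
c(\beta,f)=\inf\left\{\int\big(\Psi_\beta(-\nabla\rho,\rho)+f\rho\big)\,dx:\ \rho\in W^{1,1}(\R^n),\ \rho\geq0,\ \int\rho\,dx=1\right\}.
\]
By \eqref{coarea}, $c(\beta,f)\geq\ch(f)$.

\begin{lemma}\label{lem:min}
If $\beta>0$, then $\min u_\eta\to c(\beta,f)$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Since $z_\eta$ and $\diver z_\eta$ are bounded, every admissible $\rho$ satisfies
\[
\int\big(\Psi_\beta(-\nabla\rho,\rho)+f\rho\big)\,dx\geq\int\big(-z_\eta\cdot\nabla\rho+\beta\gamma(z_\eta)\rho+f\rho\big)\,dx=\int u_\eta\rho\,dx.
\]
Hence $\min u_\eta\leq c(\beta,f)$. By \eqref{legendre}, equality holds above for the probability density $\rho_\eta$ proportional to $\exp(-\beta u_\eta/\eta)$. So $c(\beta,f)\leq\int u_\eta\rho_\eta\,dx$.

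Let $v_\eta=u_\eta-\min u_\eta$ and $\delta>0$. By the Lipschitz bound, $\int\exp(-\beta v_\eta/\eta)\,dx$ is at least a constant times $\eta^n$. By the uniform linear growth of $v_\eta$,
\[
\int_{\{v_\eta>\delta\}}v_\eta\exp(-\beta v_\eta/\eta)\,dx=O\big(\exp(-\beta\delta/(2\eta))\big).
\]
Thus $\limsup_{\eta\to0}\int v_\eta\rho_\eta\,dx\leq\delta$, and the lemma follows.
\end{proof}

\section{Minkowski combinations of subsolutions}\label{sec:mink}

\begin{proof}[Proof of Theorem \ref{thm:mink}]
Let $A_t=(1-t)A_0+tA_1$ and $\lambda_t=(1-t)\lambda_0+t\lambda_1$. The set $A_t$ is compact. Being a union of translates of $(1-t)A_0$, it has positive volume and coincides with its support.

Fix $k$ and solve \eqref{pde} with $\beta=0$ and data $f_i=g^k_{A_i}$, for $i\in\{0,1,t\}$. Let $u_0,u_1,u_t$ be limits along a common sequence $\eta\to0$. By \eqref{data} and Lemma \ref{lem:pde}, they satisfy \eqref{three}.

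\textbf{Step 1.} We show that $u_i\leq\lambda_i$ on $A_i$ for $i=0,1$. Let $U=\{u_i\leq\lambda_i\}$. Using Lemma \ref{lem:levels}, then \eqref{submod}, and then Definition \ref{def:sub}, we get
\begin{align*}
\int_{A_i\setminus U}(u_i-f_i)\,dx&\leq P_K(A_i\cup U)-P_K(U)\\
&\leq P_K(A_i)-P_K(A_i\cap U)\leq\int_{A_i\setminus U}(\lambda_i-g)\,dx.
\end{align*}
Since $f_i\leq g$ on $A_i$, this gives $\int_{A_i\setminus U}(u_i-\lambda_i)\,dx\leq0$, that is, $|A_i\setminus U|=0$. As $U$ is closed and $A_i=\spt A_i$, we conclude that $A_i\subset U$.

\textbf{Step 2.} By Step 1 and \eqref{three}, the bounded set $U^k=\{u_t\leq\lambda_t\}$ contains $A_t$. For every measurable $G\subset A_t$, Lemma \ref{lem:levels} gives
\begin{equation}\label{Uk}
P_K(U^k)+\int_{U^k}\big(g^k_{A_t}-\lambda_t\big)\,dx=\int_{U^k}(u_t-\lambda_t)\,dx\leq\int_G(u_t-\lambda_t)\,dx\leq\F_{\lambda_t}(G).
\end{equation}
Now let $k\to\infty$. The choice $G=\emptyset$ shows that Lemma \ref{lem:compact}\,i) applies to $U^k$. The limit set is contained in $A_t$, so it equals $A_t$. Passing to the limit in \eqref{Uk} we obtain $\F_{\lambda_t}(A_t)\leq\F_{\lambda_t}(G)$, as required.
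\end{proof}

Together with Lemma \ref{lem:basic}\,iii), the theorem shows that for any two subsolutions
\begin{equation}\label{continuous}
t\mapsto|(1-t)A_0+tA_1|\quad\text{is continuous on }[0,1].
\end{equation}

\section{Rigidity at the Cheeger level}\label{sec:cheeger}

This section is devoted to the following result.

\begin{proposition}\label{prop:cheeger}
There is at most one Cheeger set, and it is convex.
\end{proposition}

The idea is the following. To first order, the term $\beta\gamma(z)$ in \eqref{pde} acts only on a region that all Cheeger sets share. Its cost per unit volume is therefore higher for a smaller Cheeger set. This is incompatible with the joint convexity in Lemma \ref{lem:pde}.

\begin{proof}
\textbf{Step 1.} We reduce to nested sets. The Cheeger sets are exactly the $h$-subsolutions. By Lemma \ref{lem:basic}\,ii) and Theorem \ref{thm:mink}, their class is closed under finite unions and Minkowski combinations. The iterates of $G\mapsto\frac12(G+G)$ converge to the convex hull of $G$ in the Hausdorff distance. By Lemma \ref{lem:basic}\,iii) and lower semicontinuity, the convex hull of a Cheeger set is thus a Cheeger set.

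It is therefore enough to consider two Cheeger sets $A\subset C$, with $C$ convex, and to prove that $|A|=|C|$. For $t\in(0,1)$ let $A_t=(1-t)A+tC$. This is a Cheeger set contained in $C$.

\textbf{Step 2.} We prove a convexity inequality. For a Cheeger set $D$ and $\beta>0$, let
\[
c_D(\beta)=\lim_{k\to\infty}c(\beta,g^k_D),
\]
where the limit is increasing. If $u$ solves \eqref{pde} with $f=g_D^k$ and $\beta\geq0$, integration over $D$ and \eqref{div} give
\begin{equation}\label{mean}
\min_{\R^n}u\leq\min_Du\leq h+\frac\beta{|D|}\int_D\gamma(z)\,dx.
\end{equation}
By Lemma \ref{lem:min}, $c_D(\beta)\leq h+\beta\Gamma$. By Lemma \ref{lem:compact}\,ii) with $w_j=0$, we also have $c_D(\beta)\geq h$.

Apply Lemma \ref{lem:pde}\,ii) to the pairs $(0,g_A^k)$, $(\beta,g_C^k)$ and $(t\beta,g_{A_t}^k)$. By \eqref{mean}, $\min u_t\leq(1-t)h+t\min u_1$. Letting $\eta\to0$ and then $k\to\infty$, we find
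\begin{equation}\label{joint}
\frac{c_{A_t}(t\beta)-h}{t\beta}\leq\frac{c_C(\beta)-h}{\beta}.
\end{equation}

\textbf{Step 3.} We bound the right-hand side of \eqref{joint}. Let $\beta_j=1/j$. By Lemma \ref{lem:min} we can choose $k_j\geq j$ and $\eta_j\in(0,1]$ such that the solution $u_j$ with parameters $\beta_j,\eta_j$ and datum $g_C^{k_j}$ satisfies
\[
\min u_j\geq c_C(\beta_j)-\beta_j^2.
\]
Let $z_j$ be the corresponding field and let $w_j=\gamma(z_j)$. Up to a subsequence, $z_j\to\zeta$ and $w_j\to w$ weakly$^*$ in $L^\infty$. Then $\zeta\in\overline K$ and, by concavity, $0\leq w\leq\gamma(\zeta)$ almost everywhere. Set $I=\int_Cw\,dx$. By \eqref{mean},
\begin{equation}\label{upper}
\limsup_{j\to\infty}\frac{c_C(\beta_j)-h}{\beta_j}\leq\frac I{|C|}.
\end{equation}
We also note that, with $\delta_j=\beta_j^2+\beta_j\Gamma\to0$,
\begin{equation}\label{super}
\diver z_j+g_C^{k_j}\geq h-\delta_j\qquad\text{in }\R^n.
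\end{equation}

\textbf{Step 4.} We show that $I>0$, by an argument of Alexandrov--Bakelman--Pucci type. Since $C$ is convex, so is $u_j$. Hence $\nabla z_j$, a product of two positive semidefinite matrices, has non-negative eigenvalues. By \eqref{pde},
\begin{equation}\label{abp}
0\leq\det\nabla z_j\leq\Big(\frac{\diver z_j}n\Big)^n\leq\Big(\frac{u_j}n\Big)^n,\qquad k_j\dist(\cdot,C)\leq u_j.
\end{equation}
Choose $R$ with $(\nabla H)^{-1}(\frac12K)\subset B(0,R)$, and let $Z_j=\{z_j\in\frac12K\}$. On $Z_j$ we have $|\nabla u_j|\leq R$. By convexity and \eqref{mean},
\[
u_j(x)\leq h+\Gamma+R\big(\dist(x,C)+\diam C\big)\qquad\text{for }x\in Z_j.
\]
Together with \eqref{abp}, this shows that $\sup_{Z_j}\dist(\cdot,C)\to0$, and that $\det\nabla z_j$ is bounded on $Z_j$ uniformly for large $j$.

Since $u_j(x)-k_j|x|$ is bounded, the range of $\nabla u_j$ contains $B(0,k_j)$. Thus $z_j(Z_j)=\frac12K$ once $k_j>R$, and the area formula gives $\liminf|Z_j|>0$. As $|Z_j\setminus C|\to0$ and $w_j\geq\gamma(0)/2$ on $Z_j$, we get $I>0$.

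\textbf{Step 5.} We show that
\begin{equation}\label{core}
\int_Gw\,dx=I\qquad\text{for every Cheeger set }G\subset C.
\end{equation}
The argument looks at Lebesgue points of $\zeta$, in the spirit of \cite{CGN}. For such a set $G$, the divergence theorem and the identity $\F(G)=h|G|$ give
\[
\int_{\partial^*G}\big(\phi_K(\nu^G)-z_j\cdot\nu^G\big)\,d\Hn+\int_G\big(\diver z_j+g-h+\delta_j\big)\,dx=\delta_j|G|.
\]
Both integrands are non-negative, the second one by \eqref{super}. So both tend to zero in $L^1$. Applying the divergence theorem to $\psi z_j$, with $\psi\in C^1_c(\R^n)$, and passing to the limit, we obtain
\begin{equation}\label{local}
\int_{\partial^*G}\psi\,\phi_K(\nu^G)\,d\Hn=\int_G\big(\zeta\cdot\nabla\psi+(h-g)\psi\big)\,dx.
\end{equation}

Let $x_0\in C$ be a Lebesgue point of $\zeta$ with $\zeta(x_0)\in K$. Since $w\leq\gamma(\zeta)$, almost every point of $C\cap\{w>0\}$ is of this kind. There is $\kappa>0$ such that $\phi_K(\nu)-\zeta(x_0)\cdot\nu\geq\kappa$ for all unit vectors $\nu$. Let $\psi$ be a cut-off function between $B(x_0,r)$ and $B(x_0,2r)$, and subtract from \eqref{local} the divergence theorem for $\psi\,\zeta(x_0)$. This gives
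\begin{equation}\label{flat}
\kappa\,P(G;B(x_0,r))\leq\frac2r\int_{B(x_0,2r)}|\zeta-\zeta(x_0)|\,dx+h|B(x_0,2r)|=o(r^{n-1}),
\end{equation}
where the right-hand side does not depend on $G$.

Suppose that $d=\dist(x_0,G)\in(0,r_0]$. Then $G$ misses $B(x_0,d)$, while $|G\cap B(x_0,2d)|\geq c_0d^n$ by \eqref{density}. By the relative isoperimetric inequality, $P(G;B(x_0,2d))\geq c_1d^{n-1}$ with $c_1=c_1(K)>0$. Comparing with \eqref{flat}, we find $d_0>0$ such that $\dist(x_0,G)\notin(0,d_0)$ for every Cheeger set $G\subset C$.

We apply this to the Cheeger sets $(1-s)G+sC$, for $s\in[0,1]$. Their distance from $x_0$ is continuous in $s$ and vanishes at $s=1$, so it vanishes at $s=0$ too. Hence $x_0\in G$, which proves \eqref{core}.

\textbf{Step 6.} We show that every Cheeger set $D\subset C$ satisfies
\begin{equation}\label{lower}
\liminf_{\beta\to0}\frac{c_D(\beta)-h}\beta\geq\frac I{|D|}.
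\end{equation}
Fix $\theta\in(0,1)$ and $\beta>0$, and put $\varepsilon=\beta(1-\theta)/\theta$. For every admissible $\rho$,
\[
\Psi_\beta(-\nabla\rho,\rho)\geq(1-\theta)\big(-z_j\cdot\nabla\rho+\beta w_j\rho\big)+\theta\,\phi_K(-\nabla\rho).
\]
Add $g_D^{k_j}\rho$ and integrate. Using \eqref{super}, the inequality $g_D^{k_j}\geq g_C^{k_j}$ and \eqref{coarea}, we get
\[
c_D(\beta)\geq c(\beta,g_D^{k_j})\geq(1-\theta)(h-\delta_j)+\theta\,\ch\big(g_D^{k_j}+\varepsilon w_j\big).
\]
By Lemma \ref{lem:compact}\,ii), there is $G_\varepsilon\subset D$ of positive volume such that
\[
\frac1{|G_\varepsilon|}\Big(\F(G_\varepsilon)+\varepsilon\int_{G_\varepsilon}w\,dx\Big)\leq\liminf_{j\to\infty}\ch\big(g_D^{k_j}+\varepsilon w_j\big)\leq h+\varepsilon\Gamma,
\]
where the last inequality follows by testing with $D$. Since $\F(G_\varepsilon)\geq h|G_\varepsilon|$, we deduce that
\[
\frac{c_D(\beta)-h}\beta\geq\frac{1-\theta}{|G_\varepsilon|}\int_{G_\varepsilon}w\,dx.
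\]
Now let $\beta\to0$ with $\theta$ fixed. We have $\F(G_\varepsilon)\leq(h+\varepsilon\Gamma)|G_\varepsilon|$. So the sets $G_\varepsilon$ are precompact in $L^1$ and, by \eqref{vol}, every limit is a Cheeger set $G\subset D$. By \eqref{core}, the average of $w$ on $G$ equals $I/|G|\geq I/|D|$. Letting finally $\theta\to0$, we obtain \eqref{lower}.

\textbf{Step 7.} By \eqref{joint}, \eqref{upper} and \eqref{lower} with $D=A_t$, we have $I/|A_t|\leq I/|C|$. Since $I>0$, this gives $|A_t|=|C|$ for all $t\in(0,1)$. By \eqref{continuous}, $|A|=|C|$.
\end{proof}

\section{Connectedness of equilibrium crystals}\label{sec:main}

If $g$ is not coercive, there is $v\neq0$ such that $g(x+sv)\leq g(x)$ for all $x\in\R^n$ and $s\geq0$ (see \cite[Section 8]{Roc}). In this case Definition \ref{def:sub} shows that
\begin{equation}\label{translate}
A+sv\text{ is a $\lambda$-subsolution whenever $A$ is one and $s\geq0$.}
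\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:free}]
If $\lambda<h$, there is no minimizer of positive volume. If $\lambda=h$, the minimizers of positive volume are the Cheeger sets, and Proposition \ref{prop:cheeger} applies.

Let $\lambda>h$, and let $M$ be a minimizer of positive volume. Then $M$ is a $\lambda$-subsolution. By Lemma \ref{lem:basic}\,i) there is a $\lambda'$-subsolution $A'$ with $\lambda'<\lambda$. If $A$ is any $\lambda$-subsolution and $t\in(0,1)$, then $A_t=(1-t)A+tA'$ is a $\lambda_t$-subsolution with $\lambda_t<\lambda$. By Lemma \ref{lem:basic}\,ii),
\[
0\leq\F_\lambda(M\cup A_t)-\F_\lambda(M)\leq(\lambda_t-\lambda)|A_t\setminus M|.
\]
Hence $A_t\subset M$, and letting $t\to0$ gives $A\subset M$. So $M$ is the largest $\lambda$-subsolution, and it is unique. By Theorem \ref{thm:mink} it contains $(1-t)M+tM$, so it is convex.

If $g$ is not coercive, then uniqueness and \eqref{translate} rule out the existence of a Cheeger set. Suppose that $g$ is coercive. By \eqref{cut} we can minimize $\F_\lambda$ among the subsets of the compact convex set $\{g\leq\lambda\}$. For $\lambda>h$ the minimum is negative, so there is a minimizer $M_\lambda\subset\{g\leq\lambda\}$ of positive volume. By \eqref{ratio} and \eqref{vol}, these sets converge to a Cheeger set along a sequence $\lambda\downarrow h$.
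\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
i) Let $\lambda_0=\F(G)/|G|$. Since $|G|<m_*$, the set $G$ is not a Cheeger set, and so $\lambda_0>h$. By Lemma \ref{lem:basic}\,i) there is a $\lambda_0$-subsolution $A_0$ with $|A_0|\leq|G|<m$.

There is also a $\lambda_1$-subsolution $A_1$ with $\lambda_1<\lambda_0$ and $|A_1|\geq m$. Indeed, if $g$ is coercive we take the Cheeger set. Otherwise we take any $\lambda_1$-subsolution with $h<\lambda_1<\lambda_0$, and we form the union of sufficiently many disjoint translates of it, using \eqref{translate} and Lemma \ref{lem:basic}\,ii).

By \eqref{continuous} there is $t\in(0,1]$ such that $A_t=(1-t)A_0+tA_1$ has volume $m$. By Theorem \ref{thm:mink} and \eqref{ratio},
\[
\frac{e(m)}m\leq\frac{\F(A_t)}{|A_t|}\leq(1-t)\lambda_0+t\lambda_1<\lambda_0.
\]

ii) Here $g$ is coercive. For $\lambda\geq h$, let $M_\lambda$ be the minimizer of $\F_\lambda$ of positive volume. By compactness, \eqref{vol} and uniqueness, $\lambda\mapsto|M_\lambda|$ is continuous. Comparison with any compact convex set $G\subset\Omega$ gives $|M_\lambda|\geq|G|-\F(G)/\lambda$, so $|M_\lambda|\to|\Omega|$ as $\lambda\to\infty$. Thus $|M_\lambda|=m$ for some $\lambda\geq h$. The equilibrium crystals of volume $m$ are then exactly the minimizers of $\F_\lambda$ of volume $m$, and we conclude by Theorem \ref{thm:free}.
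\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E$ be an equilibrium crystal of volume $m$. If $m=|\Omega|$, then $E$ is equivalent to $\Omega$. If $m_*\leq m<|\Omega|$, then $E$ is convex by Theorem \ref{thm:profile}\,ii). In both cases the statement is clear, so we assume that $m<m_*$.

\textbf{Step 1.} We show that $E$ is indecomposable. Let $\lambda=e(m)/m$. By Theorem \ref{thm:profile}\,i),
\[
\F_\lambda(G)>0=\F_\lambda(E)\qquad\text{whenever }0<|G|<m.
\]
In particular $E$ is a $\lambda$-subsolution. Suppose that $E_1,E_2$ is a partition of $E$ into sets of positive volume with $P(E)=P(E_1)+P(E_2)$. By \eqref{disjoint} for the Euclidean perimeter, $\Hn(\partial^*E_1\cap\partial^*E_2)=0$. By \eqref{disjoint} again, $\F_\lambda(E)=\F_\lambda(E_1)+\F_\lambda(E_2)>0$, which is a contradiction.

\textbf{Step 2.} We recall the proof of the known fact (see \cite[Appendix B]{FM}) that
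\begin{equation}\label{outward}
P_K(E)\leq P_K(G)\qquad\text{for every }G\supset E\text{ of finite volume.}
\end{equation}
There are $s\in[0,\infty]$ and a convex set $D$ with $\{g<s\}\subset D\subset\{g\leq s\}$ and $|G\cap D|=m$. Indeed, the level sets $\{g=s\}$ with $\inf g<s<\infty$ are negligible, and at the lowest level we can intersect with a ball. Then $\int_{G\cap D}g\leq\int_Eg$. Minimality and \eqref{cut} give $P_K(E)\leq P_K(G\cap D)\leq P_K(G)$.

\textbf{Step 3.} We construct the open representative. Let
\[
U=\R^n\setminus\spt(\R^n\setminus E),\qquad U'=\R^n\setminus\spt E,\qquad\Sigma=\R^n\setminus(U\cup U').
\]
By Lemma \ref{lem:density}, the set $E$ is bounded and has positive lower density at every point of $\Sigma$. The proof of that lemma, starting from \eqref{outward} with $G=E\cup B(x,r)$, shows that $\R^n\setminus E$ also has positive lower density there. Hence $\Sigma$ is the essential boundary of $E$. By Federer's theorem \cite[Theorem 16.2]{Mag}, $\Hn(\Sigma\setminus\partial^*E)=0$.

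It follows that $U$ is equivalent to $E$ and that $\partial U=\partial U'=\Sigma$. Moreover, every open set with boundary contained in $\Sigma$ has finite perimeter \cite[Proposition 3.62]{AFP}.

\textbf{Step 4.} We show that $U$ and $\Sigma$ are connected. Suppose that $U$ is the disjoint union of non-empty open sets $U_1,U_2$. A point of $\partial^*U_1\cap\partial^*U_2$ would lie in $\Sigma$ and have density one for $E$, so there is no such point. By \eqref{disjoint}, this contradicts Step 1. Thus $U$ is connected.

If $W$ were a bounded component of $U'$, then $\partial W\subset\Sigma$, and \eqref{disjoint} would give
\[
P_K(U\cup W)=P_K(U)-\int_{\partial^*W}\phi_K(-\nu^W)\,d\Hn<P_K(E),
\]
contradicting \eqref{outward}. Since $n\geq2$, the set $U'$ has only one unbounded component, so it is connected.

Finally, if $\R^n$ is the union of two closed connected sets, then their intersection is connected (unicoherence of $\R^n$). Hence $\partial U=\overline U\cap\overline{U'}$ is connected.
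\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} F. Alter, V. Caselles, \emph{Uniqueness of the Cheeger set of a convex body}, Nonlinear Anal. 70 (2009), 32--44.

\bibitem{ACC} F. Alter, V. Caselles, A. Chambolle, \emph{A characterization of convex calibrable sets in $\R^N$}, Math. Ann. 332 (2005), 329--366.

\bibitem{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997), 265--288.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{ATZ} J. E. Avron, J. E. Taylor, R. K. P. Zia, \emph{Equilibrium shapes of crystals in a gravitational field: crystals on a table}, J. Statist. Phys. 33 (1983), 493--522.

\bibitem{BDG} I. Bagagiolo, G. De Philippis, M. Goldman, \emph{Uniqueness and convexity of liquid drops in the large mass regime}, arXiv:2612.16779.

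\bibitem{CCDM} F. Cagnetti, M. Colombo, G. De Philippis, F. Maggi, \emph{Rigidity of equality cases in Steiner's perimeter inequality}, Anal. PDE 7 (2014), 1535--1593.

\bibitem{CC} V. Caselles, A. Chambolle, \emph{Anisotropic curvature-driven flow of convex sets}, Nonlinear Anal. 65 (2006), 1547--1577.

\bibitem{CCMN} V. Caselles, A. Chambolle, S. Moll, M. Novaga, \emph{A characterization of convex calibrable sets in $\R^N$ with respect to anisotropic norms}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008), 803--832.

\bibitem{CCN} V. Caselles, A. Chambolle, M. Novaga, \emph{Uniqueness of the Cheeger set of a convex body}, Pacific J. Math. 232 (2007), 77--90.

\bibitem{CGN} A. Chambolle, M. Goldman, M. Novaga, \emph{Fine properties of the subdifferential for a class of one-homogeneous functionals}, Adv. Calc. Var. 8 (2015), 31--42.

\bibitem{DG} G. De Philippis, M. Goldman, \emph{A two-point function approach to connectedness of drops in convex potentials}, Comm. Anal. Geom. 30 (2022); arXiv:1809.01513.

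\bibitem{FM} A. Figalli, F. Maggi, \emph{On the shape of liquid drops and crystals in the small mass regime}, Arch. Ration. Mech. Anal. 201 (2011), 143--207.

\bibitem{FZ} A. Figalli, Y. R.-Y. Zhang, \emph{Strong stability for the Wulff inequality with a crystalline norm}, Comm. Pure Appl. Math. 75 (2022), 422--446.

\bibitem{GPS} M. Gallo, F. Petitta, M. Squassina, \emph{Optimal power concavity of the variational mean curvature via singular $1$-Laplace problems}, arXiv:2610.28321.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Ind} E. Indrei, \emph{On the equilibrium shape of a crystal}, arXiv:2008.02238.

\bibitem{IK} E. Indrei, A. Karakhanyan, \emph{On the three-dimensional shape of a crystal}, arXiv:2406.00241.

\bibitem{Kor} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

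\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem{McC} R. J. McCann, \emph{Equilibrium shapes for planar crystals in an external field}, Comm. Math. Phys. 195 (1998), 699--723.

\bibitem{Per} M. Perugini, \emph{Rigidity of Steiner's inequality for the anisotropic perimeter}, arXiv:1911.03920.

\bibitem{Roc} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Sal} P. Salani, \emph{Combination and mean width rearrangements of solutions of elliptic equations in convex sets}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 763--783.

\end{thebibliography}

\end{document}
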